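\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\def\ka{K\"ahler}

\begin{document}

\title[Gieseker Stability on K\"ahler Manifolds]{A Kobayashi-Hitchin Correspondence\\ for Gieseker Stability\\ on Compact K\"ahler Manifolds}
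\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gieseker stability and semistability of holomorphic vector bundles on an arbitrary compact \ka\ manifold are characterized in terms of hermitian metrics. The Hermite-Einstein equation is perturbed by a Bergman kernel of small balls, and every Gieseker stable bundle is shown to carry a solution, unique up to scale. No assumption is made on the \ka\ class or on the singularities of the Seshadri filtration. The main tool is a Riemann-Roch formula for local Bergman kernels which holds uniformly under bubbling.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact \ka\ manifold of dimension $n$. Buchdahl and Schumacher \cite{bs1,bs2} constructed a moduli space of slope polystable bundles on $X$. In the absence of an ample line bundle, canonical metrics hold their construction together: its points and its topology come from the Hermite-Einstein connections of Donaldson and Uhlenbeck-Yau \cite{do,uy}. Compact moduli spaces in algebraic geometry rest on the finer notion of Gieseker stability. This notion makes sense for every \ka\ class, with the Hilbert polynomials
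$$
P_F(k)=\int_X\ch(F)\,e^{k\omega}\td(X),\qquad p_F=P_F/\rk F .
$$
However, a Gieseker stable bundle that is not slope stable has no Hermite-Einstein metric. The question addressed here is which metrics take its place.

Two partial answers are known. For projective $X$ and an integral class, Wang \cite{wa} proved that Gieseker stability is detected by balanced metrics (see also \cite{ps,gr,hk}). These are defined by global sections of $E\otimes L^k$, with $L$ ample. For general \ka\ manifolds Leung \cite{le} introduced the almost Hermite-Einstein equation. His theorem, like its generalization by Dervan, McCarthy and Sektnan \cite{dms}, assumes that the graded object of a Seshadri filtration is {\em locally free}. This hypothesis excludes bubbling and allows a perturbation argument. It already fails for rank two bundles on surfaces.

In this article both restrictions are removed. A line bundle $L^k$ with curvature $k\omega$ exists on every small ball, for every real $k$. The Bergman kernels of $E\otimes L^k$ on these balls define a global endomorphism $\cB_k(E,h)$ of $E$. The equation to be studied is
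\begin{equation}\label{eq:main}
K_k(h):=\frac{i}{2\pi}\Lambda F(h)+\eps_k\,\cB_k(E,h)=c\cdot\mathrm{id}_E ,
\end{equation}
where the numbers $0<\eps_k\le k^{-n-1}$ are arbitrary. It will be shown that {\em every Gieseker stable bundle carries a solution for all large $k$, unique up to scale}. Furthermore {\em $E$ is Gieseker semistable if and only if \eqref{eq:main} can be solved up to an error $o(\eps_k)$, and Gieseker stable if and only if in addition the approximate solutions form a bounded set modulo scaling}. The precise statement is Theorem~\ref{th:main}. Exact solvability for strictly semistable bundles is not decided here, and no claim is made about Leung's own equation.

The main problem is the lack of global sections. On a projective manifold the integrated trace of the global Bergman kernel is a dimension, whatever the metric. For local kernels this fails, and the usual asymptotic expansions do not apply, because the curvature of the relevant metrics concentrates at uncontrolled scales. Theorem~\ref{th:rr} together with Proposition~\ref{pr:tame} shows that nevertheless
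$$
\int_X\tr\cB_k(E,h)\,dV=P_E(k)+O(k^{-\infty})
$$
{\em uniformly} over all metrics whose mean curvature is sufficiently close to a constant multiple of the identity.

Several ideas are borrowed. The shape of \eqref{eq:main} is that of the orthonormal vortex equation for coherent systems \cite{bg}. Limits of holomorphic sections under bubbling were studied by Chen and Sun \cite{cs} for tangent cones, and by Zhou \cite{zh} on surfaces. Proposition~\ref{pr:tame} serves a similar purpose in all dimensions. Kernels defined only near the diagonal occur in the fractional index theory of Mathai, Melrose and Singer \cite{mms}. Estimates for projections onto polynomial submodules are also the subject of the Arveson-Douglas conjecture \cite{bd,dft}; those papers are not used. A different quantization of transcendental classes is due to Popovici \cite{po}.

\section{Local Bergman Endomorphisms}\label{se:berg}

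Throughout, $X$ is connected, $n\ge2$, and $dV=\omega^n/n!$ has total mass one. The bundle $E$ has rank $r$. The mean curvature is $K(h)=\frac i{2\pi}\Lambda F(h)$, the degree is $\int\tr K(h)\,dV$, and $\mu=\deg E/r$. Recall that $E$ is {\em Gieseker stable} (resp.\ {\em semistable}) if $p_F(k)<p_E(k)$ (resp.\ $\le$) for large $k$, for every saturated $F\subset E$ with $0<\rk F<r$. Either condition implies slope semistability.

Fix finitely many charts, each a neighborhood of the closed ball of radius $3$ in $\C^n$. Coordinate balls are denoted by $B(x,t)$. Fix $\rho>0$ so small that geodesic balls of radius at most $4\rho$ are Stein and contractible, and each lies in the ball $B(0,\frac14)$ of some chart. Let $U_y$ be the geodesic ball of radius $\rho$ about $y$. Fix a smooth function $\chi(x,y)\ge0$, positive exactly for $d(x,y)<\rho/2$, with $\int\chi(x,y)\,dV(y)=1$.

On a ball, $L^k$ denotes the trivial line bundle with metric $e^{-k\varphi}$, where $\frac i{2\pi}\partial\db\varphi=\omega$. Two choices of $\varphi$ are related by a holomorphic isometry, unique up to a constant of modulus one. Hence $\Hom(L^k_y,L^k_x)$ is globally defined near the diagonal of $X\times X$.

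\begin{definition}
Let $\cG$ be a torsion-free sheaf with a metric $h$, and let $(s_{y,j})_j$ be an orthonormal basis of the space of square integrable holomorphic sections of $\cG\otimes L^k$ on $U_y$. Then
$$
\cB_k(\cG,h)(x)=\int_X\chi(x,y)\sum_j\langle\,\cdot\,,s_{y,j}(x)\rangle\,s_{y,j}(x)\;dV(y).
$$
\end{definition}

For a subsheaf $F\subset E$ and a smooth metric $h$ on $E$, the same formula defines $\cB_k(F,h)$ as a self-adjoint endomorphism of $E$. It has the form $\kappa(h)h$. The $L^2$ products are linear in $h$ and the sections are holomorphic, so $h\mapsto\kappa(h)$ is smooth as a map from $C^0$ to every $C^m$.

\begin{lemma}\label{le:basic}
Let $F\subset E$ be saturated and $k\ge1$.
\begin{itemize}
\item[(i)] If $K(h)\le C_0$, then $0\le\cB_k(F,h)\le\cB_k(E,h)\le Ck^n$, with $C$ depending only on $C_0$ and the fixed data.
\item[(ii)] Let $a$ be the maximum over $X$ of the eigenvalues of $h^{-1}h'$, attained at an eigenvector $e\in E_x$. Then for $\Theta=K$ and for $\Theta=\cB_k(F,\cdot)$,
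$$
\langle\Theta(h')e,e\rangle_{h'}/|e|^2_{h'}\ge\langle\Theta(h)e,e\rangle_h/|e|^2_h .
$$
\item[(iii)] If $\pi_F$ is the orthogonal projection onto $F$, then
$$
\int\tr(\pi_FK_k(h))\,dV\ge\deg F+\eps_k\int\tr\cB_k(F,h)\,dV .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Sections of $F$ form a closed subspace of those of $E$. Holomorphic sections of $E\otimes L^k$ satisfy $\Delta\log|s|\ge-Ck$. The mean value inequality on balls of radius comparable to $k^{-1/2}$ gives (i).

In (ii) scale so that $a=1$. Then $h'\le h$, and the functional $s\mapsto\langle s(x),e\rangle$ is the same for both metrics. Its norm is larger for the smaller $L^2$ norm, which is the claim for $\cB_k$. For $K$, take a holomorphic section with $s(x)=e$ and $\nabla^hs(x)=0$, and use that $\log(|s|_{h'}/|s|_h)$ has a maximum at $x$.

Part (iii) follows from (i) and the Chern-Weil formula for subsheaves.
\end{proof}

\section{Summary of Previous Results}\label{se:prl}

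The following results will be used.

\begin{itemize}
\item[(a)] $E$ is slope semistable if and only if $\sup|K(h)-\mu|$ can be made arbitrarily small \cite{ko,ja,lz}.

\item[(b)] Let integrable unitary connections have curvature bounded in $L^2$ and mean curvature bounded in $L^\infty$, with respect to smoothly convergent \ka\ metrics. Then a subsequence converges modulo gauge, weakly in $W^{1,p}_{loc}$ with $p>2n$, outside a closed set of locally finite $(2n-4)$-dimensional Hausdorff measure \cite[Thm.~5.2]{uy}. If the connections come from metrics on $E$ with $K\to\mu$ uniformly, the limit extends to a reflexive polystable sheaf of slope $\mu$ \cite{basi}.

\item[(c)] Bounds for $h$, $h^{-1}$ and $K(h)$ imply interior $C^{1,\alpha}$ bounds for $h$ \cite[Prop.~1]{basi}.

\item[(d)] A coherent sheaf on $X\times T$, with $T$ compact and reduced, has a flat strict transform after a modification of $T$ \cite{hi}. If $X$ is replaced by a neighborhood of a compact set, the same holds near that set after finitely many finite sequences of local blow-ups with nowhere dense centers. Compact subsets of the resulting spaces cover a neighborhood of any given point of $T$ \cite{hlt}.

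\item[(e)] Given a finite free resolution of a coherent sheaf near a point of $\C^n$, there are arbitrarily small {\em privileged} polydiscs about the point. On these, the complex of Banach spaces of holomorphic functions continuous up to the boundary is split exact \cite{dou}.

\item[(f)] A coherent sheaf $\cG$ on a compact complex manifold is represented by a smooth graded bundle $D=\bigoplus_{j\le0}D^j$ with an antiholomorphic superconnection $A$ of total degree one, $A^2=0$. Locally $A$ is smoothly conjugate to $\db+v$, where $(D,v)$ is a holomorphic free resolution of $\cG$. Moreover $\ch\cG=\sum(-1)^j\ch D^j$ \cite{bl}, \cite[Ch.~5, 6]{bsw}.

\item[(g)] Let $\cD_0$ be the Dolbeault-Dirac operator twisted by $L^k$ and by a smooth bundle with unitary connection. Assume bounded geometry and uniformly positive curvature of $L$. Then for large $k$ the nonzero spectrum of $\cD_0^2$ lies in $[ck,\infty)$, and $\|\cD_0u\|^2\ge ck\|u\|^2$ if $u$ has no component of form degree zero \cite[Ch.~1, 8]{mm}.
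\end{itemize}

\section{Uniform Division}\label{se:div}

An {\em analytic family} is a holomorphic matrix $G_t(z)$ defined near $T\times\overline{B(0,1)}$, where $T$ is a compact subset of a reduced complex space. The image sheaf of $G_t$ is denoted by $M_t\subset\cO^m$, and its sections carry the Euclidean norm of $\cO^m$. The family is called {\em flat} if the cokernel of $G$ is flat over the parameter space.

\begin{lemma}\label{le:flat}
All sheaves $M_t$ of an analytic family occur in finitely many flat families.
\end{lemma}

\begin{proof}
Apply (d) to the cokernel, and choose generators for the kernel of the map from $\cO^m$ to its strict transform. This does not change $M_t$ outside the exceptional sets. Pull the original family back to these sets and use induction on the dimension of the parameter space.
\end{proof}

\begin{lemma}\label{le:div}
For a flat family there are $c,N>0$ with the following property. If $t\in T$, $|y|\le\frac34$ and $0<w\le\frac18$, then every bounded section $s$ of $M_t$ on $B(y,w)$ equals $G_tf$ on $B(y,cw)$, with $\sup|f|\le w^{-N}\sup|s|$.
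\end{lemma}

\begin{proof}
First let $w\ge\frac1{32}$. Near $(t_0,y_0)$ extend $G$ to a finite free resolution of its cokernel. By flatness it restricts to a resolution for each $t$. Choose a small privileged polydisc for $t_0$. A split exact complex of Banach spaces remains exact under small perturbations, with uniform bounds for preimages. Compactness gives the claim in this case.

Next apply Lemma~\ref{le:flat} and the first case to the family $G_t(y+\zeta z)$ with parameters $(t,y,\zeta)$, $|\zeta|\le\frac14$. This gives the following for $w\le\frac1{32}$. A section on $B(y,w)$ bounded by one is, on $B(y,cw)$, a combination of at most $C$ sections that are bounded by one on $B(y,8w)$, with holomorphic coefficients bounded by $C$. After $O(|\log w|)$ repetitions the first case applies.
\end{proof}

A {\em $q$-cochain of width $w$} on an open set $U$ assigns to each $(y_0,\dots,y_q)\in U^{q+1}$ a holomorphic section on $\bigcap B(y_i,w)$. The \v Cech differential is denoted by $\check\delta$. Cochains are restricted to smaller widths without comment.

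\begin{proposition}\label{pr:B}
Fix an analytic family, $q\ge1$ and $C_0$. There are $c,N>0$ such that the following holds. Let $B(x,\varrho)\subset B(0,1)$ and $w\le c\varrho$. Let $\psi$ be plurisubharmonic with $|\nabla^2\psi|\le C_0w^{-2}$. Let $u$ be a $q$-cocycle of width $w$ on $B(x,\varrho)$ with values in $M_t$ and $|u|\le e^\psi$. Then $u=\check\delta b$ on $B(x,\varrho/2)$, where $b$ has width $cw$, values in $M_t$, and $|b|\le(\varrho/w)^Ne^\psi$.
\end{proposition}

\begin{proof}
Add $x$ and $\varrho$ to the parameters and rescale. By Lemma~\ref{le:flat} it may be assumed that the ball is $B(0,1)$ and that the family is flat. Locally in $T$ it then has a finite free resolution near the closed ball, all of whose matrices are flat families.

For a free sheaf the claim follows from the \v Cech-Dolbeault isomorphism, with a partition of unity at scale $w$, and H\"ormander's estimate. In general lift $u=G_tf$ by Lemma~\ref{le:div}. The weight causes no difficulty, since on a ball of radius $w$ it differs by a bounded amount from the real part of an affine holomorphic function. Now $\check\delta f$ is a $(q+1)$-cocycle with values in $\ker G_t$. By induction on the length of the resolution, $\check\delta f=\check\delta f'$ with $f'$ in $\ker G_t$. Then $f-f'=\check\delta b'$ by the free case, and $b=G_tb'$. Each step loses a power of $w$, a constant factor in the width, and a small fixed part of the radius.
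\end{proof}

\section{Approximate Hermite-Einstein Metrics}\label{se:ahe}

In this section $E$ is slope semistable, and $h$ is a smooth metric with $|K(h)-\mu|\le1$. {\em All constants are independent of $h$.} The curvature is bounded in $L^2$ by the Chern-Weil formula. Since $\tr K(h)$ is bounded, $h$ can be scaled so that $\det h$ is uniformly equivalent to a fixed metric. Determinants of maps $E\to\cO^r$ are regarded as functions by means of fixed local frames of $\det E$.

Two classical facts will be needed. First, suppose that a holomorphic function $p$ satisfies $|p|\le C$ on $B(x,\varrho)$ and $\sup_{B(x,\varrho/2)}|p|\ge1/C$. The three circles theorem gives
\begin{equation}\label{eq:three}
\sup_{B(y,t)}|p|\le C'\sup_{B(y,t/2)}|p|,\qquad\sup_{B(y,t)}|p|\ge(t/\varrho)^{N}
\end{equation}
for $B(y,t)\subset B(x,\varrho/2)$. By Montel's theorem, a product of two such functions is again of this type.

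Second, let $\sigma:E\to\cO^r$ be holomorphic on $B(y,2t)$ with $|\sigma s|\le|s|_h$. Then every holomorphic section $s$ on $B(y,t)$ satisfies
\begin{equation}\label{eq:frame}
|s(y)|_h\le C\Big(\sup_{B(y,t/2)}|\det\sigma|\Big)^{-C}\sup_{B(y,t)}|\sigma s| .
\end{equation}
Indeed, $\log|s|_h\le\log|\sigma s|-\log|\det\sigma|+C$ by Cramer's rule, and $\Delta\log|s|_h\ge-C$. Apply the mean value inequality. The mean over $B(y,t)$ of a negative plurisubharmonic function on $B(y,2t)$ is at least a fixed multiple of its supremum over $B(y,t/2)$.

\subsection{Frames at all scales}
The next proof uses the description of instantons by jumping lines and loop groups (cf.\ \cite{at}).

\begin{lemma}\label{le:frames}
For all $x$ and all small $\varrho$ there is a holomorphic map $\sigma:E\to\cO^r$ on $B(x,\varrho)$ with $|\sigma s|\le|s|_h$ and $\sup_{B(x,\varrho/2)}|\det\sigma|\ge1/C$.
\end{lemma}

\begin{proof}
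{\em Scaled energy.} At an integrable connection the functionals $\int|F|^2$ and $\int|\Lambda F|^2$ have the same first variation. In the direction $\iota_YF$, for a vector field $Y$, the second of these variations is $O(\int|\nabla Y||\Lambda F||F|)$. Let $\xi$ be a decreasing cut-off function with $\xi'^2\le C\xi$. Price's computation \cite{pr} then gives $\vartheta'\ge-Ct(1+\vartheta)$ for $\vartheta(t)=t^{4-2n}\int\xi(d(x,\cdot)/t)|F|^2$. So the energy remains bounded when balls are rescaled to unit size.

Consider any sequence $W_i$ of such rescalings of $E^*$. It suffices to find a subsequence and, on some fixed ball about $0$, $r$ uniformly bounded holomorphic sections whose determinants have a nonzero limit. Arguing by contradiction, this gives the assertion on $B(x,\theta\varrho)$ for some $\theta\in[1/C,1]$. The dependence on $\theta$ is removed by starting with the radius $C\varrho$ and using \eqref{eq:three}.

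{\em Compactifying a family of discs.} By (b), $W_i\to W_\infty$ outside a closed set $\Sigma$ of Hausdorff codimension at least four. A generic line through $0$ meets $\Sigma$ in a set of length zero. The same is true for the local projection of $\Sigma$ along that line. Hence there is a small polydisc $\Delta'\times\Delta_w\times\Delta_z\subset\C^{n-2}\times\C\times\C$ about $0$, in linear coordinates, such that $\Sigma$ does not meet $\overline{\Delta'}\times\partial(\Delta_w\times\Delta_z)$.

Let $\Omega$ be a thin annulus about $\partial\Delta_z$. By the Oka-Grauert principle $W_\infty$ has a holomorphic frame near the closure of $\Delta'\times\Delta_w\times\Omega$. It can be chosen to extend as a frame over the $z$-disc at one point of $\{0\}\times\partial\Delta_w$. Since the set is a Stein compact, this frame is a limit of holomorphic frames $e^i$ of $W_i$. Gluing in the trivial bundle by $e^i$ gives bundles $\widehat W_i$ on $\Delta'\times\Delta_w\times\PP^1$.

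Near $\{0\}\times\partial\Delta_w$ the limit bundle is trivial on all lines $\PP^1$ outside a proper analytic set. Adjust $\Delta_w$ and shrink $\Delta'$ so that it is trivial on all lines over a neighborhood of $\overline{\Delta'}\times\partial\Delta_w$. For large $i$ the same holds for $\widehat W_i$. Over that neighborhood, the frames $s^i_1,\dots,s^i_r$ of $\widehat W_i$ that are standard at $z=\infty$ converge.

{\em Jumping lines.} The first direct image of $\widehat W_i(-1)$ is locally the cokernel of a square matrix. Its determinant defines the divisor of a Weierstrass polynomial $p_i$ in $w$. As $p_i$ annihilates the cokernel, the sections $p_is^i_j$ extend holomorphically over $\Delta'\times\Delta_w\times\PP^1$.

Restrict $\widehat W_i$ to a point of $\Delta'$ and extend it trivially to $\PP^1\times\PP^1$ by the frame $s^i$. By Riemann-Roch, $\deg p_i$ is the second Chern number of this bundle. A connection on it is obtained by patching the given one to the trivial connections of the frames. The patching takes place where the connections are bounded in $W^{1,p}$. The Chern-Weil formula, averaged over $\Delta'$, therefore bounds $\deg p_i$ in terms of the energy. Hence $|p_i|$ is bounded above and below on $\Delta'\times\partial\Delta_w$.

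{\em Bounds.} Let $s=p_is^i_j$. The maximum principle in $w$, applied in the frame $e^i$, bounds $s$ on $\Delta'\times\Delta_w\times\Omega$. On each $z$-disc $\Delta_z\log|s|\ge-C|F|$. Green's formula on these discs bounds the integral of $\log^+|s|$ over the polydisc by $C(1+\int|F|)$. Since $\Delta\log^+|s|\ge-C$, the sections are locally uniformly bounded. Their determinants are bounded below near $\Delta'\times\partial\Delta_w\times\Delta_z$, so they do not tend to zero.
\end{proof}

\subsection{Seshadri filtrations}
On a projective manifold, $E$ would now be embedded into a sum of ample line bundles. The following sheaf is a substitute. It represents the dual of the fiber at a general point, as in Tannakian duality.

\begin{lemma}\label{le:I}
There are a reflexive semistable sheaf $I$ of slope $\mu$ and an injection $\iota_0=(f_1,\dots,f_r):E\to I^r$, with linearly independent components, such that $\dim\Hom(G,I)\le\rk G$ for every saturated $G\subset I^r$ of slope $\mu$.
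\end{lemma}

\begin{proof}
Let $U$ be the open set on which a fixed Seshadri filtration of $E$ consists of subbundles. Then every saturated $F\subset E^m$ of slope $\mu$ is a subbundle on $U$. This holds for any torsion-free sheaf with such a filtration, by induction on its length. Namely, let $S$ be the first term. If $F\cap S\ne0$, then $S\subset F$ by stability, and one passes to the quotient. Otherwise $F$ embeds into the quotient and agrees there with its saturation in codimension one. Being reflexive on $U$, it equals the saturation on $U$. Applied to kernels and images, this shows that maps between torsion-free subquotients $F_2/F_1$ of such sheaves, and between their reflexive hulls, have constant rank on $U$.

Fix $x\in U$. Choose a maximal saturated $F_0\subset E\otimes E_x^*$, zero or of slope $\mu$, on whose fiber at $x$ the trace vanishes. Let $I$ be the reflexive hull of the quotient, and let $\ell:I_x\to\C$ be induced by the trace. If $f:G\to I$ is nonzero, the saturation of its image has slope $\mu$ and fiber $f(G_x)$. By maximality $\ell\circ f_x\ne0$. So $\Hom(G,I)$ injects into $G_x^*$. Finally let $f_j(e)=e\otimes\xi_j$ for a basis $\xi_j$ of $E_x^*$. Then $\ell\circ(f_j)_x=\xi_j$, which gives the remaining claims.
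\end{proof}

Put $\cI=I^r$. In each chart, generators of $I^*$ give an embedding $\cI\subset\cO^\nu$ and a Euclidean norm $|\cdot|$. These norms are comparable on overlaps.

\begin{lemma}\label{le:iota}
There is $\delta\in(0,1)$ with the following property. If $|K(h)-\mu|\le\delta$, then there is $g\in GL_r(\C)$ such that $\iota=g\iota_0$ satisfies $|\iota s|\le C|s|_h$, and in each chart some $r\times r$ minor $d$ of $\iota$ satisfies $\sup_{B(0,1)}|d|\ge1/C$.
\end{lemma}

\begin{proof}
Give the span of the $f_j$ the $L^2$ product defined by $h$ and the Euclidean norms on the balls $B(0,2)$. Choose $g$ so that the components of $\iota$ are orthonormal. The mean value inequality gives the upper bound.

Suppose that the lower bound fails along a sequence with $K(h_i)\to\mu$, and let $E_\infty$ be the limit from (b). The components of $\iota$ subconverge outside the bubbling set. The limits extend to maps $E_\infty\to I$, and they are orthonormal by dominated convergence. The image of $\iota_\infty:E_\infty\to\cI$ has slope $\mu$, because both sheaves are semistable of that slope. Its saturation admits $r$ independent maps to $I$, so it has rank $r$ by Lemma~\ref{le:I}. Hence $\iota_\infty$ has a nonzero minor in every chart, a contradiction.
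\end{proof}

A set of subsheaves of $\cI$ is called {\em bounded} if its members are fibers of finitely many families with flat quotient over compact manifolds. For fixed $F\subset E$, the sheaves $g\iota_0(F)$, with $g$ any nonzero matrix, form a bounded set $\fG_F$. This follows from (d), resolution of singularities and Noetherian induction on $\PP(\mathrm{End}\,\C^r)$. Only finitely many Hilbert polynomials occur in a bounded set.

\subsection{Polynomial models}
From now on $\tau=k^{-1/2}$ and $R=\tau\log k$. Suprema of measurable functions are essential suprema.

\begin{definition}\label{de:tame}
Fix a bounded set $\fG$ and numbers $\eta,N>0$. A sheaf $\cG\in\fG$ with a measurable metric $h$ is {\em $k$-tame} if the following hold in each chart, for all holomorphic sections $s$ of $\cG$ on balls $B\subset B(0,1)$ of radius at least $\tau/\log k$.
\begin{itemize}
\item[(T1)] $|s|\le N|s|_h$, and $\sup_{\frac12B}|s|_h\le k^N\sup_B|s|$.
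\item[(T2)] For each $x\in B(0,\frac12)$ there is an $r\times\nu$ matrix $A_x$ of polynomials, of degree at most $N$ and with coefficients bounded by $k^N$, such that for $B\subset B(x,R)$
$$
|A_xs|\le|s|_h,\qquad\sup_{\frac12B}|s|_h\le k^\eta\sup_B|A_xs| .
$$
\end{itemize}
\end{definition}

The point of (T2) is that the exponent $\eta$ can be small.

\begin{proposition}\label{pr:tame}
For every $\eta>0$ there are $N$ and $k_0$ with the following property. Let $|K(h)-\mu|\le\delta$, let $\iota$ be as in Lemma~\ref{le:iota}, and let $F\subset E$. Then $(\iota(F),h)$ is $k$-tame with respect to $\fG_F,\eta,N$ for all $k\ge k_0$.
\end{proposition}

\begin{proof}
It suffices to take $F=E$. Let $\iota':E\to\cO^r$ consist of the rows of $\iota$ that give the minor $d$. Then (T1) follows from \eqref{eq:three} and \eqref{eq:frame} for $\iota'$.

Let $\eta'>0$ be small, and put $\varrho=\tau k^{\eta'}$ and $m=\sup_{B(x,\varrho)}|d|$. Take $\sigma$ from Lemma~\ref{le:frames} and consider the holomorphic matrix
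$$
A=m^{-1}\sigma\circ\mathrm{adj}(\iota'),\qquad\text{so that}\qquad A\iota'=(d/m)\,\sigma .
$$
By \eqref{eq:three}, $A$ is bounded on $B(x,\varrho)$ by a fixed power of $k$. Moreover \eqref{eq:three} applies to $\det(A\iota')=(d/m)^r\det\sigma$. So this determinant has supremum at least $k^{-N_1\eta'}$ on every ball in $B(x,3R)$ of radius at least $\tau/(4\log k)$. Here $N_1$ does not depend on $\eta'$.

Since $R/\varrho=k^{-\eta'}\log k$, a Taylor polynomial $A'$ of $A$, of a degree depending only on $\eta'$, differs from $A$ by less than $k^{-2N_1\eta'}$ on $B(x,3R)$. Then $|A'\iota's|\le2|s|_h$, and $\det(A'\iota')$ satisfies the same lower bound up to a factor two. Now \eqref{eq:frame} gives (T2) for $A_x\iota=\frac12A'\iota'$, with the factor $Ck^{CN_1\eta'}$. It remains to choose $\eta'$ small.
\end{proof}

The normalization of $h$ is irrelevant for this statement, since $g$ can be scaled along with $h$.

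\section{A Riemann-Roch Formula}\label{se:rr}

\begin{theorem}\label{th:rr}
There is $\eta=\eta(n)>0$ such that for all $\fG$ and $N$,
$$
\int_X\tr\cB_k(\cG,h)\,dV=P_\cG(k)+O(k^{-\infty}),
$$
uniformly over all $k$-tame pairs $(\cG,h)$. The same holds if the radius of the balls $U_y$ is doubled.
\end{theorem}

A quantity is called {\em moderate} if it is bounded by some power of $k$. The symbol $\equiv$ denotes equality up to $O(k^{-\infty})$. Both are meant uniformly in the tame pair. Sections of $\cG\otimes L^k$ are measured with $h$. For sections of smooth bundles, all covariant derivatives are included.

A section is {\em localized at $x$} if it is moderate and $\equiv0$ outside $B(x,Ck^{-1/4})$. A kernel $H(z,x)$, defined near the diagonal, is {\em local} if its columns $H(\cdot,x)$ are localized at $x$. Modulo $\equiv$, local kernels can be composed. The trace $\Tr H=\int\tr H(x,x)\,dV$ satisfies $\Tr HH'\equiv\Tr H'H$. None of this requires a global line bundle.

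\subsection{Localization of the Bergman kernel}
The first step is to cut off holomorphic sections with a small loss.

\begin{lemma}\label{le:cut}
Let $|x|\le\frac14$ and $3R\le t\le Ck^{-1/4}$. Let $s$ be a moderate holomorphic section of $\cG\otimes L^k$ on $B(x,t+3R)$. There is a moderate holomorphic section $s'$ on $B(0,\frac13)$ such that $s'\equiv s$ on $B(x,t-R)$, $s'\equiv0$ outside $B(x,t+R)$, and
$$
\int_{||z-x|-t|<R}|s'|_h^2\le k^{1/8}\int_{||z-x|-t|<3R}|s|_h^2+O(k^{-\infty}).
$$
\end{lemma}

\begin{proof}
Let $a(y)$ be a point of the lattice $\tau\mathbb Z^{2n}$ nearest to $y$. Consider the simplicial complex whose simplices are the sets of lattice points of diameter at most $C_n\tau$. Its dimension depends only on $n$. For suitable $C_n$, the map $a$ induces a chain map $a^*$ from simplicial cochains to scalar cochains of width $\tau$. For an oriented simplex $\sigma$, with a chosen vertex $x_\sigma$ and indicator cochain $1_\sigma$, put $u_\sigma=s\cdot a^*1_\sigma$. Then
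$$
\check\delta u_\sigma=\sum_{\sigma'}[\sigma':\sigma]\,u_{\sigma'} ,
$$
where $[\sigma':\sigma]$ are the incidence numbers. The sum of the $u_a$ over all vertices $a$ is $s$.

By descending induction on $q=\dim\sigma\ge1$, $(q-1)$-cochains $b_\sigma$ of width $c_q\tau$ on $B(x_\sigma,\theta_qR)$ will be constructed such that
\begin{equation}\label{eq:carrier}
\check\delta b_\sigma=u_\sigma-\sum_{\sigma'}[\sigma':\sigma]\,b_{\sigma'},\qquad
|b_\sigma(z)|_h\le k^{C_q\eta}\,m_\sigma\,e^{-\gamma_q|z-x_\sigma|^2/\tau^2}.
\end{equation}
Here $m_\sigma=\sup_{B(x_\sigma,C_q\tau)}|s|_h$. All constants are positive and independent of $k$, and $C_q$ depends only on $n$.

The right-hand side of the equation is a cocycle by induction. After halving $\gamma_{q+1}$, it obeys a Gaussian bound centered at $x_\sigma$. The matrix $A_{x_\sigma}$ is injective on $\cG$ by (T2). The sheaves $A_{x_\sigma}\cG$ lie in finitely many analytic families, because $\fG$ is bounded and the matrices have bounded degree. Apply Proposition~\ref{pr:B} to this sheaf with the weight
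$$
\psi=k\varphi/2-\gamma_q|z-x_\sigma|^2/\tau^2 ,
$$
which is plurisubharmonic for small $\gamma_q$. The loss is a power of $R/\tau=\log k$. Returning to the metric $h$ by (T2) costs a factor $Ck^\eta$. This proves \eqref{eq:carrier}.

For a vertex $a$, the expression $s_a=u_a-\sum[\sigma':a]\,b_{\sigma'}$ is a $0$-cocycle. So it is a holomorphic section on $B(a,\theta_0R)$, and it obeys the Gaussian bound. When the $s_a$ are summed over a set of vertices, the terms $b_{\sigma'}$ cancel except for edges leaving the set. Therefore
$$
\sum_{|a-z|<\theta_0R/4}s_a(z)\equiv s(z).
$$

The $0$-cochain equal to $s_a$ for $|y-a|<\theta_0R/2$, and to zero otherwise, has coboundary $\equiv0$. Apply (T1) and Proposition~\ref{pr:B} for $\cG$ itself, with $\varrho=1$ and $\psi=k\varphi/2$. This shows that the cochain is $\equiv$ a holomorphic section $\tilde s_a$ on $B(0,\frac13)$. Put $s'=\sum_{|a-x|<t}\tilde s_a$. The first two claims follow.

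By (T2) and the mean value inequality, $\tau^{2n}m_a^2\le Ck^{2\eta}\int_{B(a,C\tau)}|s|_h^2$. Summing the Gaussians gives the last claim with a factor $Ck^{C(n)\eta}$. This determines $\eta(n)$.
\end{proof}

Let $\Pi_y(z,x)$ be the Bergman kernel of $\cG\otimes L^k$ on $U_y$, and put
$$
\Pi(z,x)=\int\chi(x,y)\,\Pi_y(z,x)\,dV(y).
$$
Its columns are holomorphic, and $\Tr\Pi=\int\tr\cB_k(\cG,h)\,dV$.

\begin{lemma}\label{le:local}
The kernel $\Pi$ is local, and $\Pi s\equiv s$ for localized holomorphic sections $s$.
\end{lemma}

\begin{proof}
Let $d(x,y)\le\frac34\rho$, and let $s=\Pi_y(\cdot,x)e$ with $|e|_h=1$. Point evaluations in the interior have moderate norm by (T1), so $s$ is moderate. Let $m(t)$ be the integral of $|s|_h^2$ over $U_y\setminus B(x,t)$. With $s'$ from Lemma~\ref{le:cut}, the reproducing property gives
$$
\langle s-s',s\rangle_{L^2}=\langle(s-s')(x),e\rangle\equiv0 .
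$$
Hence
$$
m(t+3R)\le2k^{1/8}\big(m(t-3R)-m(t+3R)\big)+O(k^{-\infty}).
$$
This inequality can be iterated about $k^{1/4}/(6\log k)$ times, which yields $m(k^{-1/4})\equiv0$. So $\Pi_y$ is local in the interior of $U_y$.

By Lemma~\ref{le:cut}, a moderate holomorphic section on $B(x,Ck^{-1/4})$ is $\equiv$ a section on all of $U_y$, after a slight shrinking of the ball. It is therefore reproduced by $\Pi_y$ modulo $\equiv$. Together with hermitian symmetry this gives $\Pi_y\equiv\Pi_{y'}\Pi_y\equiv\Pi_{y'}$ on interior overlaps. Thus $\Pi\equiv\Pi_y$ there.
\end{proof}

\subsection{The index}
Apply (f) to the finitely many flat families containing $\fG$, and restrict to the fibers. This gives $(D,A)$ for $\cG$, with uniform bounds for $A$ and for its local normal forms. Let $C^j$ denote the local smooth sections of $\Lambda^{0,\bullet}\otimes D\otimes L^k$ of total degree $j$. Let $e$ be the map from $C^0$ to smooth sections of $\cG\otimes L^k$ that is induced by the augmentation $D^0\to\cG$. It has moderate pointwise norm by (T1), and $eA=0$ on $C^{-1}$.

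Put $\cD=A+A^*$. It differs from a Dirac operator as in (g) by a bounded endomorphism. Extend the data of a chart to $\C^n$ with bounded geometry. The spectrum of $\cD$ then lies in $[-C,C]\cup\{|\lambda|\ge c\sqrt k\}$. Let $\phi\in C_c^\infty(\mathbb R)$ be even and equal to one near $0$. For large $k$, $\phi(k^{-1/3}\cD)$ is the projection onto the bounded part of the spectrum.

By finite propagation speed, the kernel of this projection is local, and modulo $\equiv$ it is independent of the extension. So it defines local projections $\Pi^j$ of $C^j$ over $X$ which commute with $A$, modulo $\equiv$. By (g), $\Pi^j\equiv0$ for $j>0$. Write $1-\phi(k^{-1/3}\lambda)=\lambda^2G(\lambda)$. For localized $\beta\in C^j$ with $A\beta\equiv0$ one obtains
\begin{equation}\label{eq:homot}
\beta-\Pi^j\beta\equiv AA^*G(\cD)\beta .
\end{equation}

\begin{lemma}\label{le:index}
$\sum_{j\le0}(-1)^j\Tr\Pi^j\equiv P_\cG(k)$.
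\end{lemma}

\begin{proof}
Let $f$ be an even Schwartz function with $f(0)=1$ whose Fourier transform is supported in a small fixed interval. Then $f(\cD)$ has a globally defined kernel supported near the diagonal. Its supertrace does not depend on $f$. Indeed, the difference of two such functions is $\lambda^2f_1(\lambda)$, with the same support condition, and $\cD^2f_1(\cD)$ is half the supercommutator of $\cD$ and $\cD f_1(\cD)$.

The functions $\phi(k^{-1/3}\lambda)$ and $e^{-t\lambda^2}$ agree with such functions up to $O(k^{-\infty})$ and $O(t^\infty)$ respectively. So the sum is $\equiv$ the integrated constant term of the local heat supertrace.

The last number is defined when $k\omega$ is replaced by any closed real two-form $\theta$, with a local unitary connection of curvature $-2\pi i\theta$. It is a polynomial in $\theta$. For integral $\theta$ it equals $\int\ch(\cG)e^\theta\td(X)$ by the Atiyah-Singer theorem. Every closed form is a real linear combination of integral ones, so the two polynomials coincide.
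\end{proof}

\subsection{Comparison of the traces}

\begin{lemma}\label{le:exact}
The following hold for localized sections.
\begin{itemize}
\item[(i)] If $\alpha\in C^0$ and $A\alpha\equiv0$, then $e\alpha$ is $\equiv$ a holomorphic section.
\item[(ii)] A holomorphic section of $\cG\otimes L^k$ is $\equiv e\beta$ for a localized $\beta\in C^0$ with $A\beta\equiv0$.
\item[(iii)] Let $\alpha\in C^j$ with $j\le0$ and $A\alpha\equiv0$. If $j=0$, assume also $e\alpha\equiv0$. Then $\alpha\equiv A\beta$ for a localized $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
On a ball of radius $\tau$ use the normal form $A=\db+v$. Apply the Dolbeault lemma, beginning with the highest form degree. On a smaller ball this gives $\alpha\equiv\alpha_0+A\beta$, with moderate terms, where $\alpha_0$ is a holomorphic section of $D^j\otimes L^k$.

In (i), the sections $e\alpha_0$ form a $0$-cochain with coboundary $\equiv0$, and Proposition~\ref{pr:B} applies.

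The matrices $v$ and $e$ are flat families, so Lemma~\ref{le:div} applies to them with moderate constants. This gives (ii) on balls of radius $c\tau$. In (iii) one has $v\alpha_0\equiv0$ or $e\alpha_0\equiv0$. One application of Lemma~\ref{le:div} makes this expression exactly zero, and a second gives a preimage under $v$. So (iii) also holds on such balls.

The local solutions $\beta_a$ are patched in the usual way. Their differences have local primitives $\beta_{ab}$ by (iii), and so on. The process stops because $C^\bullet$ is bounded below. With a partition of unity $(\chi_a)$ at a sufficiently small scale $c\tau$, a solution is
$$
\beta=\sum\pm\,\chi_{a_0}\,\db\chi_{a_1}\wedge\dots\wedge\db\chi_{a_p}\wedge\beta_{a_0\dots a_p}.
$$
All terms can be taken to be zero where the given section is $\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rr}]
Put $d^0=e\Pi^0$, and $d^j=A\Pi^j$ for $j<0$. Lemma~\ref{le:local} and Lemma~\ref{le:exact}(i) give $\Pi d^0\equiv d^0$.

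Lift the columns of $\Pi$ by Lemma~\ref{le:exact}(ii), and apply $\Pi^0$. By \eqref{eq:homot} this gives a local kernel $H^1\equiv\Pi^0H^1$ with $d^0H^1\equiv\Pi$. The choices can be made measurably, since modulo $\equiv$ only countably many columns need to be lifted.

Proceeding downwards from $j=0$, the columns of $\Pi^j-H^{j+1}d^j$ satisfy the hypothesis of Lemma~\ref{le:exact}(iii). So there are local kernels $H^j\equiv\Pi^{j-1}H^j$ with
$$
\Pi^j\equiv H^{j+1}d^j+d^{j-1}H^j .
$$
The alternating sum of the traces telescopes:
$$
\sum_{j\le0}(-1)^j\Tr\Pi^j\equiv\Tr(H^1d^0)\equiv\Tr\Pi .
$$
Lemma~\ref{le:index} completes the proof. The argument is the same for balls of radius $2\rho$.
\end{proof}

\section{Existence of the Canonical Metrics}\label{se:main}

Put $c_k=\mu+\eps_k\,p_E(k)$. For $\gamma>0$ let $\cS_k(\gamma)$ be the set of smooth metrics with
$$
\sup_X|K_k(h)-c_k\,\mathrm{id}_E|_h\le\gamma\,\eps_k .
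$$
A set of metrics is {\em bounded modulo scaling} if suitable constant multiples of its members are uniformly equivalent to a fixed metric. The main result reads as follows.

\begin{theorem}\label{th:main}
Let $E$ be a holomorphic vector bundle on a compact \ka\ manifold, and let $0<\eps_k\le k^{-n-1}$.
\begin{itemize}
\item[(i)] $E$ is Gieseker semistable if and only if, for every $\gamma>0$, the set $\cS_k(\gamma)$ is nonempty for all large $k$.
\item[(ii)] $E$ is Gieseker stable if and only if, for every sufficiently small $\gamma>0$, the set $\cS_k(\gamma)$ is nonempty and bounded modulo scaling for each large $k$.
\item[(iii)] If $E$ is Gieseker stable, then for all large $k$ there is a smooth metric solving \eqref{eq:main} for some constant $c$. It is unique up to a constant factor, and $c=c_k+\eps_kO(k^{-\infty})$.
\end{itemize}
\end{theorem}

\subsection{Outline of the proof}
Necessity follows by applying Theorem~\ref{th:rr} to subsheaves. For existence, a continuity method in the spirit of Uhlenbeck and Yau is run for fixed $k$ (compare also the twisted equations in \cite{wyy}). The whole path consists of metrics to which Proposition~\ref{pr:tame} applies. If it degenerates, the embeddings $\iota$ converge to a map of lower rank. Its image is a tame quotient of $E$, and Theorem~\ref{th:rr} shows that this quotient destabilizes.

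Below $\eps=\eps_k$, and $o_k$ stands for a term $O(k^{-\infty})$ that is uniform in the metrics. For slope semistable $E$, fix by (a) a metric $h_0$ with $|K(h_0)-\mu|\le\delta_1:=\delta/10$. A metric $f$ is {\em normalized} if the maximum over $X$ of the eigenvalues of $h_0^{-1}f$ is one.

\subsection{Degenerating sequences}

\begin{proposition}\label{pr:deg}
Let $E$ be slope semistable and let $k$ be large and fixed. Let $f_i$ be normalized metrics with $|K(f_i)-\mu|\le\delta$ and
$$
K_k(f_i)\le c+t_if_i^{-1}h_0,\qquad t_i\to0 .
$$
Then there is a nonzero quotient $Q\in\fG_E$ of $E$ with
$$
\mu+\eps\,(p_Q(k)+o_k)\le c .
$$
If $\rk Q=r$, then a subsequence of $(f_i)$ is uniformly equivalent to $h_0$.
\end{proposition}

\begin{proof}
Let $\iota_i=g_i\iota_0$ be given by Proposition~\ref{pr:tame}. By the two inequalities of (T1), the $g_i$ are bounded and stay away from zero. Pass to a subsequence with $g_i\to g\ne0$, and put $Q=g\iota_0(E)$ and $q=\rk Q$. Since $E$ and $\cI$ are semistable of slope $\mu$, the sheaf $Q$ has slope $\mu$. It is a subbundle of $\cI$ outside an analytic set $Z$ of codimension at least two. If $q=r$, then $\det f_i$ does not tend to zero, by (T1). As $\log\det(h_0^{-1}f_i)$ has bounded oscillation, the last assertion follows.

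For local holomorphic $s$, the functions $|s|^2_{f_i}$ are bounded and their Laplacians are bounded below. So a subsequence of $(f_i)$ converges almost everywhere to a semidefinite form $f$. The inequalities (T1) and (T2) pass to the limit, because for each $x$ the matrices $A_x$ range over a compact set. By (T1), $f$ descends to a metric on $Q$. Sections of $Q$ on balls lift to $E$. Hence $(Q,f)$ is $k$-tame.

Near a point outside $Z$, choose sections $s_1,\dots,s_q$ of $E$ that lift a frame of $Q$. Let $\pi_i$ be the $f_i$-orthogonal projection onto their span. Their Gram matrices are locally bounded above and below, by (T1). Since curvature decreases in subbundles,
\begin{equation}\label{eq:gram}
-\tfrac i{2\pi}\Lambda\partial\db\log|s_1\wedge\dots\wedge s_q|^2_{f_i}\le qc+O(t_i)-\eps\tr\big(\pi_i\cB_k(E,f_i)\big).
\end{equation}

Let $\cB'_k$ be defined by the balls of radius $2\rho$. Take finitely many orthonormal sections of $Q\otimes L^k$ on such a ball, and lift them to $E\otimes L^k$. The $L^2(f_i)$ Gram matrices of the lifts on $U_y$ converge to a matrix that is at most the identity. For each lift $\tilde s$ of a section $s$, one has $|\pi_i\tilde s|_{f_i}\to|s|_f$ almost everywhere. Consequently
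$$
\liminf\,\tr\big(\pi_i\cB_k(E,f_i)\big)\ge\tr\cB'_k(Q,f).
$$
By Fatou's lemma, \eqref{eq:gram} gives $K(\det f)\le qc-\eps\tr\cB_k'(Q,f)$ in the sense of distributions on $X\setminus Z$.

By (T1) and $f\le h_0$, the local weights of $\det f$ on $\det Q$ are $O(1+|\log d(\cdot,Z)|)$. Since $Z$ has real codimension at least four, the inequality can be integrated against cut-off functions tending to one. The result is
$$
q\mu\le qc-\eps\int\tr\cB'_k(Q,f)\,dV ,
$$
and Theorem~\ref{th:rr} applies.
\end{proof}

\subsection{The continuity method}
A slightly more general operator will be needed. For a saturated $F\subset E$ and $0\le\beta\le1$ put
$$
\cK(h)=K_k(h)+\beta\eps k^{-n}\cB_k(F,h).
$$
It is invariant under scaling and satisfies the comparison principle of Lemma~\ref{le:basic}(ii).

\begin{proposition}\label{pr:cont}
Let $E$ be Gieseker semistable and $k$ large. There are normalized metrics $f_i\in\cS_k(C\beta+|o_k|)$ and a number $c_*$ with the following property. If a subsequence of $(f_i)$ is uniformly equivalent to $h_0$, then $\cK(h)=c_*$ has a smooth solution with $|K(h)-\mu|\le\delta$.
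\end{proposition}

\begin{proof}
By Lemma~\ref{le:basic}(i), for large $k$ one has $0\le\cK(h)-K(h)\le\delta_1$ whenever $K(h)\le\mu+1$. Put $c_0=\mu-2\delta_1$ and $h_*=h_0(\cK(h_0)-c_0)$, so that $\delta_1h_0\le h_*\le4\delta_1h_0$. Consider
\begin{equation}\label{eq:path}
\cK(h)=c+h^{-1}h_*,\qquad c\ge c_0 .
\end{equation}
For $c=c_0$ it is solved by $h_0$.

The term $h^{-1}h_*$ is strictly decreasing in $h$. So Lemma~\ref{le:basic}(ii) shows that solutions $h_c$ increase with $c$. Applied at the maximum of $h_c^{-1}h_0$, it also gives $c\le\mu+2\delta_1$. It follows that $0<h_c^{-1}h_*\le4\delta_1$ and $|K(h_c)-\mu|\le\delta$.

The linearization of \eqref{eq:path} is a Laplace operator plus a compact operator, so it has index zero. Suppose that $hu\ne0$ lies in its kernel, with $u$ self-adjoint. After a change of sign, the largest eigenvalue of $u$ on $X$ is positive. Apply Lemma~\ref{le:basic}(ii) to $h$ and $h(1+tu)$ and differentiate at $t=0$. On the extremal eigenvector, the left-hand side of \eqref{eq:path} has nonnegative derivative and the right-hand side has negative derivative. This is a contradiction, so solvability is an open condition.

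By (c) and elliptic regularity, the solution persists as long as it stays bounded. Hence there is a maximal interval $[c_0,c_*)$, and $\sup|h_0^{-1}h_c|\to\infty$ as $c\to c_*$. Let $f_i$ be the normalizations along a sequence $c\to c_*$. The last assertion of the proposition follows from (c), because in that case $h_c^{-1}h_*\to0$ uniformly.

Since $K_k\le\cK$, Proposition~\ref{pr:deg} applies with the constant $c_*$. Only finitely many polynomials $p_Q$ occur, and $p_Q(k)\ge p_E(k)$ for large $k$ by semistability. Thus $c_*\ge c_k+\eps o_k$. On the other hand, integrating the trace of \eqref{eq:path} and using Theorem~\ref{th:rr} gives
$$
c+\frac1r\int\tr(h_c^{-1}h_*)\,dV\le c_k+\eps(C\beta+o_k).
$$
So for $c$ close to $c_*$, both $|c-c_k|$ and the integral are at most $\eps(C\beta+|o_k|)$. Finally $\Delta\log\tr(h_c^{-1}h_0)\ge-C$, since both mean curvatures are bounded. Hence the supremum of $\tr(h_c^{-1}h_*)$ is bounded by a fixed multiple of its integral.
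\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{le:basic}(i), every $h\in\cS_k(\gamma)$ satisfies $|K(h)-\mu|=O(1/k)$.

(i) If $E$ is Gieseker semistable, use Proposition~\ref{pr:cont} with $\beta=0$. Conversely, suppose that the sets are nonempty. Then $E$ is slope semistable by (a). Let $F\subset E$ be saturated of slope $\mu$, and let $h\in\cS_k(\gamma)$. Lemma~\ref{le:basic}(iii), Proposition~\ref{pr:tame} and Theorem~\ref{th:rr} give
$$
p_F(k)+o_k\le p_E(k)+\gamma .
$$
As $\gamma$ is arbitrary, the polynomial $p_F-p_E$ is nonpositive for large $k$.

(ii) Let $E$ be Gieseker stable. There is $\gamma_0>0$ such that $p_Q(k)-p_E(k)\ge2\gamma_0$ for large $k$ and all nonzero $Q\in\fG_E$ of rank less than $r$. Let $\gamma\le\gamma_0$. If $\cS_k(\gamma)$ were unbounded modulo scaling, it would contain normalized metrics whose smallest eigenvalue tends to zero. Proposition~\ref{pr:deg} would then give such a sheaf $Q$ with $p_Q(k)+o_k\le p_E(k)+\gamma$, which is impossible for large $k$.

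Conversely, the condition implies semistability by (i). Suppose that $F$ is saturated, $0<\rk F<r$ and $p_F=p_E$. Given a small $\gamma$, choose $\beta>0$ so small that the metrics of Proposition~\ref{pr:cont} lie in $\cS_k(\gamma)$ for large $k$. Boundedness yields a solution of $\cK(h)=c_*$. Taking the trace over $F$ and over $E$ gives
$$
c_k+\eps\big(\beta k^{-n}p_F(k)+o_k\big)\le c_*=c_k+\eps\Big(\beta\,\frac{\rk F}r\,k^{-n}p_F(k)+o_k\Big).
$$
Since $k^{-n}p_F(k)\to1$, this is a contradiction.

(iii) Existence follows from Proposition~\ref{pr:cont} with $\beta=0$ and from (ii). The value of $c$ follows from Theorem~\ref{th:rr}.

Let $h$ and $h'$ be two solutions. Lemma~\ref{le:basic}(ii), applied in both directions, shows that their constants agree. Scale so that $h'\le h$ and $F_x:=\ker(h-h')_x\ne0$ for some $x$. For $e\in F_x$, both inequalities of that lemma must be equalities. So for almost all $y$ near $x$, the functional $s\mapsto\langle s(x),e\rangle$ has the same norm for both metrics on $U_y$. Its extremal section $\Pi_y(\cdot,x)e$ then has the same $L^2$ norm for $h$ and $h'$, and hence takes values in the spaces $F_z$.

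The map $e\mapsto\Pi_y(x,x)e$ is injective, and $\dim F_z$ is upper semi-continuous. As $X$ is connected, the $F_z$ form a holomorphic subbundle $F$. For a holomorphic section $s$ of $F$, the identity $h'(s,\cdot)=h(s,\cdot)$ gives $h'(\nabla's,\cdot)=h(\nabla s,\cdot)$. Since $h'<h$ on $F^\perp$, the second fundamental form for $h'$ is strictly longer than that for $h$, unless both vanish. The metrics agree on $F$, and so do the mean curvature forms of $E$. By the Gauss-Codazzi equation, the second fundamental forms therefore vanish, and $F$ is a direct summand. A Gieseker stable bundle is indecomposable, so $F=E$ and $h=h'$.
\end{proof}

\begin{corollary}
If \eqref{eq:main} is solvable for arbitrarily large $k$, then $E$ is Gieseker semistable. In particular, suppose that no strictly Gieseker semistable bundle has the Chern character of $E$. Then $E$ is Gieseker stable if and only if \eqref{eq:main} is solvable for all large $k$.
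\end{corollary}

\begin{proof}
Comparison with a fixed metric by Lemma~\ref{le:basic}(ii) bounds $c$ from above. By Lemma~\ref{le:basic}(i) and integration, $|K(h)-\mu|=O(1/k)$. So $E$ is slope semistable, and $c=c_k+\eps o_k$ by Theorem~\ref{th:rr}. The argument for Theorem~\ref{th:main}(i) now applies along the given values of $k$.
\end{proof}

\end{document}
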